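# Giant components in level sets of eigenvectors of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elon proved that the level sets of the Gaussian wave on the $d$-regular tree have a percolation threshold. We prove that the percolation probability is continuous, so there is no percolation at the threshold. We then prove that the same transition holds for the actual eigenvectors of a random $d$-regular graph, as Elon and Smilansky observed numerically. For every fixed $d\ge3$, simultaneously for all nontrivial eigenvectors and all levels, the largest component of the level set has the density predicted by the Gaussian wave, and all other components are sublinear.

## 1. Introduction

Fix $d\ge3$. Let $T_d$ be the $d$-regular tree with root $o$, and let $I=[-2\sqrt{d-1},2\sqrt{d-1}]$. For $\lambda\in I$, the *Gaussian wave* $\Psi=\Psi^\lambda$ is the unique automorphism-invariant centred Gaussian process on $T_d$ with variance one that satisfies $\sum_{u\sim v}\Psi_u=\lambda\Psi_v$ [E]. Put
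$$\theta(\lambda,\alpha)=\mathbb P\big(o\text{ lies in an infinite component of }\{\Psi^\lambda>\alpha\}\big).$$

Let $G$ be a uniformly random simple $d$-regular graph on $n$ vertices, with adjacency matrix $A$. An *eigenpair* is a pair $(\lambda,f)$, with $f$ real, such that
$$Af=\lambda f,\qquad \sum_v f(v)=0,\qquad \sum_v f(v)^2=n.$$
Write $\hat\lambda$ for the point of $I$ nearest to $\lambda$. Let $L_1(f,\alpha)\ge L_2(f,\alpha)$ be the sizes of the two largest components of the subgraph induced on $\{f>\alpha\}$.

The *lift* of $f$ is its composition with a uniformly random covering map $T_d\to G$. It is an invariant process on $T_d$. Distances between laws of such processes refer to a fixed metric for weak convergence.

### Previous results

* Elon [E, Theorem 1.3] proved that there is a finite $\alpha_c(\lambda)$ such that $\{\Psi^\lambda>\alpha\}$ percolates for $\alpha<\alpha_c$ and does not for $\alpha>\alpha_c$. The case $\alpha=\alpha_c$ was left open.
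* Elon and Smilansky [ES] found numerically that eigenvectors of $G$ undergo a transition at $\alpha_c(\lambda)$.
* Backhausz and Szegedy [BS] proved that the lift of every eigenvector is close to $\sigma\Psi$ for some $\sigma\in[0,1]$. He, Huang and Yau [HHY] obtained $\sigma=1$ for a fixed number of extreme eigenvectors. He, Huang and Wang [HHW] obtained $\sigma=1$ for all eigenvalues in a compact subset of the interior of $I$.
* Ganguly, McKenzie, Mohanty and Srivastava [GMMS, §7] showed that the two largest nodal domains together contain at least $(1-2\Lambda/(d-\Lambda))n$ vertices. Here $\Lambda$ is the largest absolute value of a nontrivial eigenvalue. This bound is nontrivial for $d\ge35$.

Local convergence alone does not produce a giant component, since the locally infinite clusters could form many components of sublinear size. For the Gaussian free field on $G$ this was overcome in [CK, Č]. That field is still random once the graph is given, whereas the eigenvectors are determined by the graph.

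### New results

**Theorem 1.** For every fixed $d\ge3$, in probability as $n\to\infty$,
$$\sup_{(\lambda,f)}\ \sup_{\alpha\in\mathbb R}\left(\Big|\frac{L_1(f,\alpha)}n-\theta(\hat\lambda,\alpha)\Big|+\frac{L_2(f,\alpha)}n\right)\longrightarrow0,$$
where the first supremum is over all eigenpairs of $G$.

**Theorem 2.** The function $\theta$ is jointly continuous on $I\times\mathbb R$. In particular, $\theta(\lambda,\alpha_c(\lambda))=0$.

Thus there is a unique giant component below $\alpha_c$, and none at or above $\alpha_c$. To cover all eigenvectors, we also close the gap between the spectral ranges of [HHW] and [HHY].

**Theorem 3.** There is $c>0$ such that, with probability tending to one, every eigenpair satisfies $|n^{-1}\sum_v f(v)^4-3|\le n^{-c}$. Moreover, uniformly over eigenpairs, the lift of $f$ is within $o(1)$ of $\Psi^{\hat\lambda}$.

The *nodal domains* of $f$ are the components of $\{f>0\}$ and of $\{f<0\}$.

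**Corollary 4.** With probability tending to one, the following hold uniformly over eigenpairs.

* If $d\ge8$, every eigenvector has exactly two nodal domains of linear size. Each has $(\theta(\hat\lambda,0)+o(1))n$ vertices.
* If $d=3$ and $\lambda\le0$, every nodal domain has $o(n)$ vertices.

We do not obtain rates for the $o(n)$ terms.

### Method and credit

The main new step is an entropy inequality *conditional on an eigenvector*, valid for arbitrary marks on the edges (Propositions 6 and 8). Two macroscopic families of large components would give a nontrivial colouring of the infinite clusters of $\Psi$. We show that such a colouring violates the inequality (Proposition 10).

Star–edge entropy counting is taken from [BS]. The resolvent noise in §3 and the high-noise expansion in §4 were used in [HHW], in the bulk and without marks. The weighted frame in Lemma 7 has counterparts in [BS, HHW]; we also need its degenerate case at the spectral edge. The mass-transport arguments go back to Häggström [H].

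## 2. Preliminaries

Constants depend only on $d$. We write $H$ for Shannon entropy, $h$ for differential entropy and $h_2$ for binary entropy. For a random vector $Z$ in a Euclidean space, $D(Z)$ is its relative entropy with respect to the standard Gaussian on that space.

Let $\rho$ be the Kesten–McKay law, with density $d\sqrt{4(d-1)-x^2}/(2\pi(d^2-x^2))$ on $I$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $A$.

### 2.1 Cited inputs

There are $b>0$, $C<\infty$ and $\varepsilon_n\to0$ such that the following hold with probability tending to one.

**(G1)** [HY, Theorems 1.2–1.4]. For $2\le i\le n$ we have $|\lambda_i-\gamma_i|\le n^{-b}$, where $\gamma_i\in I$ satisfies $\rho([\gamma_i,\infty))=i/n$. Every eigenpair has $\|f\|_\infty\le(\log n)^C$.

**(G2)** [HY, Theorem 4.2], restated in [HMY, Theorem 2.4]. All vertices $v$, apart from at most $n^{1-b}$ *exceptional* ones, have the following two properties. The ball of radius $b\log n$ around $v$ is a tree. For $u,u'$ within distance one of $v$, the entry $(A-z)^{-1}_{uu'}$ is within $n^{-b}$ of the corresponding entry on $T_d$, whenever $|\operatorname{Re}z|\le d$ and $n^{-b}\le\operatorname{Im}z\le1$.

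**(G3)** [BS, main theorem]. For every eigenpair, the lift of $f$ is within $\varepsilon_n$ of $\sigma\Psi^{\lambda'}$ for some $\sigma\in[0,1]$ and $\lambda'\in I$.

### 2.2 Stars

A *random star* $(v_0,\dots,v_d)$ of $G$ consists of a uniform vertex $v_0$ and its neighbours in uniformly random order. On $T_d$, we write $\Psi_0,\dots,\Psi_d$ for the values at $o$ and at its neighbours $1,\dots,d$.

For $|\lambda|<d$, write $\lambda=d\cos\vartheta$ with $\vartheta\in(0,\pi)$. In $\mathbb R^d$ fix a unit vector $w_0$ and unit vectors $u_1,\dots,u_d\perp w_0$ with $\langle u_i,u_j\rangle=-1/(d-1)$ for $i\ne j$. Put
$$w_i=\cos\vartheta\,w_0+\sin\vartheta\,u_i\qquad(1\le i\le d).$$
Then $w_0,\dots,w_{d-1}$ is a basis and $\sum_{i\ge1}w_i=\lambda w_0$. Let $P_i$ be the orthogonal projection onto $E_i=\operatorname{span}(w_0,u_i)$. Let $\tau_i$ be the reflection of $E_i$ that exchanges $w_0$ and $w_i$.

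The inner products of the $w_j$ at tree distance $0,1,2$ are
$$\phi_0(\lambda)=1,\qquad\phi_1(\lambda)=\frac\lambda d,\qquad\phi_2(\lambda)=\frac{\lambda^2-d}{d(d-1)}.$$
These are the covariances forced by the eigenvalue equation. Let $\xi$ be a standard Gaussian in $\mathbb R^d$ and put $Y_j=\langle\xi,w_j\rangle$. For $\lambda\in I$, the vector $(Y_j)$ has the law of $(\Psi_j)$.

For an eigenpair and a random star, define $W\in\mathbb R^d$ by
$$f(v_j)=\langle W,w_j\rangle\qquad(0\le j\le d).$$
The variables $f(v_j)$ have the same means and covariances as the $Y_j$. Hence $W$ has mean zero and identity covariance. Its law is invariant under the orthogonal maps that fix $w_0$ and permute the $u_i$. The law of $P_iW$ is invariant under $\tau_i$.

For a random vector $V=(V_0,\dots,V_{d-1})$, define the scale-invariant quantity
$$\Phi(V)=h(V)-\tfrac d2h(V_0,V_1).$$
The Gram determinant of $u_1,\dots,u_{d-1}$ is $d^{d-2}/(d-1)^{d-1}$. For $Y=(Y_0,\dots,Y_{d-1})$ this gives
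$$\Phi(Y)=\tfrac{d-2}4\log(d^2-\lambda^2)-\tfrac{d-1}2\log(d-1).$$

We claim that for small $\eta>0$ and $\operatorname{dist}(\lambda,I)\le\eta$,
$$\int\log|x-\lambda-i\eta|\,d\rho(x)=-\Phi(Y)+O(\eta).\tag{1}$$
For $\operatorname{Im}z>0$, write $z=\kappa^{-1}+(d-1)\kappa$ with $|\kappa|<(d-1)^{-1/2}$. The Stieltjes transform $\int(z-x)^{-1}d\rho=\kappa/(1-\kappa^2)$ is bounded. Integrating it gives
$$\int\log|z-x|\,d\rho=-\log|\kappa|-\tfrac{d-2}2\log|1-\kappa^2|,$$
which is therefore a Lipschitz function of $z$. As $z\to\hat\lambda$, we have $|\kappa|^2\to1/(d-1)$ and $|1-\kappa^2|^2\to(d^2-\hat\lambda^2)/(d-1)^2$. This proves (1).

### 2.3 Counting labellings

Let $\mathcal A$ be an alphabet of size $\lfloor n^{1/(4d)}\rfloor$. For a labelling $x$ of the directed edges of $G$ by $\mathcal A$, and a random star, put $y_i=(x(v_0,v_i),x(v_i,v_0))$ and
$$\Sigma(x)=H(y_1,\dots,y_d)-\tfrac d2H(y_1).$$

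**Lemma 5.** With probability tending to one,
$$\sum_xe^{-n\Sigma(x)}\le e^{C\sqrt n\log n}.\tag{G4}$$

*Proof.* We may use a uniform matching of $m=nd$ half-edges, since it is simple with probability bounded below. A labelling is determined by the array that gives each half-edge the pair (own label, partner's label).

Let $\mu$ be the symmetrised empirical star law of such an array, and let $\pi$ be its marginal on $\mathcal A^2$. There are at most $(n+1)^{|\mathcal A|^{2d}}$ possible laws $\mu$. Each array with law $\mu$ has $\mu^{\otimes n}$-probability $e^{-nH(\mu)}$, so there are at most $e^{nH(\mu)}$ of them.

A compatible matching must pair entries $(j,k)$ with entries $(k,j)$. Put $m_{jk}=m\pi(j,k)$. The number of compatible matchings is either zero or
$$\prod_{j<k}m_{jk}!\prod_j(m_{jj}-1)!!\le\prod_{j,k}\sqrt{m_{jk}!}.$$
The total number of matchings is $(m-1)!!\ge\sqrt{m!/m}$. By the standard lower bound for multinomial coefficients, the probability of compatibility is at most
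$$\sqrt m\,(m+1)^{|\mathcal A|^2/2}e^{-mH(\pi)/2}.$$
So the sum in (G4) has expectation $e^{O(\sqrt n\log n)}$, and Markov's inequality finishes the proof. ∎

Call $G$ *good* if it satisfies (G1)–(G4). From now on all graphs are good and $n$ is large.

## 3. An entropy inequality with marks

A *marking* is any map $\omega$ from the directed edges of $G$ to $\{0,1\}^2$. It may depend on $G$ and $f$ in any way. For a random star put
$$\omega_i=(\omega(v_0,v_i),\omega(v_i,v_0)),\qquad\omega_*=(\omega_1,\dots,\omega_d).$$
Let $Z_r=rW+\sqrt{1-r^2}\,\xi$, with $\xi$ independent of the star.

**Proposition 6.** There is $\delta>0$ such that for every eigenpair, every marking and every $0\le r\le1-1/\log n$,
$$D(Z_r)-\tfrac d2D(P_1Z_r)\le H(\omega_*\mid Z_r)-\tfrac d2H(\omega_1\mid P_1Z_r)+n^{-\delta}.$$

We use three elementary facts. In them, dimensions and mark alphabets are fixed.

**(a)** An integer-valued variable $J$ satisfies $H(J)\le\frac12\log\big(2\pi e(\mathbb EJ^2+\frac1{12})\big)$.

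This follows by adding an independent uniform variable on $[-\frac12,\frac12]$ and using the Gaussian maximum-entropy bound.

**(b)** Let $U,U'$ be integer vectors with second moments $n^{O(1)}$, whose laws are within $\varepsilon\in[1/n,1/2]$ in total variation. Then $|H(U)-H(U')|=O(\varepsilon\log n)$.

Indeed, couple them to disagree with probability $\varepsilon'\le\varepsilon$. Then $H(U\mid U')\le h_2(\varepsilon')+\varepsilon'H(U\mid U\ne U')$, and (a) bounds the last entropy by $O(\log(n/\varepsilon'))$. The same holds with $U$ and $U'$ exchanged.

**(c)** Let $V=F+N$ in $\mathbb R^k$, where $F$ is finite-valued and $N$ is a centred Gaussian independent of $(F,\omega)$, with covariance between $C^{-1}\mathrm{Id}$ and $C\,\mathrm{Id}$. Then for $\eta\le1$, uniformly in $F$,
$$H(\lfloor V/\eta\rfloor,\omega)+k\log\eta=h(V)+H(\omega\mid V)+O(\eta).$$

Indeed, the error is the relative entropy of the density of $(V,\omega)$ with respect to its average over grid cells. By joint convexity, it suffices to bound this for a translate of the density of $N$. For such a density, the oscillation of its logarithm over the cell containing the sample has expectation $O(\eta)$.

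*Proof of Proposition 6.* Put
$$a=\min\Big(\frac b2,\frac1{20d}\Big),\qquad\eta=n^{-a},\qquad z=\lambda+i\eta,\qquad t=\frac r{\sqrt{1-r^2}}\le\sqrt{\log n}.$$

**Step 1: the noise.** Define $s>0$ by $s^{-2}=\int|x-z|^{-2}d\rho$. The density of $\rho$ is bounded. Also $\rho([\lambda-2\eta,\lambda+2\eta])\ge c\eta^{3/2}$, because $\operatorname{dist}(\lambda,I)\le\eta$. Hence
$$c\eta\le s^2\le C\eta^{1/2}.\tag{2}$$
Let $g$ be a centred Gaussian vector in $\mathbb R^n$ with covariance
$$\Gamma=s^2\big((A-\lambda)^2+\eta^2\big)^{-1}=s^2\eta^{-1}\operatorname{Im}(A-z)^{-1}.$$
Note that $\|\Gamma\|\le\eta^{-2}$.

On $T_d$, the corresponding entry at distance $j\le2$ is $\int\phi_j\,d\nu$, where $d\nu=s^2|x-z|^{-2}d\rho$. The measure $\nu$ is a probability measure with $\int(x-\lambda)^2d\nu\le s^2$. So this entry equals $\phi_j(\lambda)+O(s)$.

By (G2), on each star with a nonexceptional centre, the covariance of $(g_{v_0},\dots,g_{v_{d-1}})$ is within $O(\eta^{1/4})$ of that of $Y$. The latter is uniformly nondegenerate. Hence the two laws are within $O(\eta^{1/4})$ in total variation.

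**Step 2: a set of typical perturbations.** Put $X=tf+g$ and $V_j=tf(v_j)+Y_j$ for $0\le j<d$. With $X$ held fixed and the star random, let $k_j=\lfloor X_{v_j}/\eta\rfloor$, and let $\mu_X$ be the law of
$$U=(k_0,\dots,k_{d-1},\omega_*).$$
Let $\mu^*$ be the law of $(\lfloor V/\eta\rfloor,\omega_*)$. Let $\mathcal B\subset\mathbb R^n$ be the set of $X$ satisfying:

1. $\|X\|_\infty\le\eta^{-2}$;
2. $|g^{\mathsf T}\Gamma^{-1}g-n|\le\eta n$, where $g=X-tf$;
3. $\|\mu_X-\mu^*\|_{TV}\le C_1\eta^{1/4}$.

We claim that $\mathbb P(X\in\mathcal B)\ge1/2$ if $C_1$ is large. Condition 1 fails with superpolynomially small probability, by (G1) and $\|\Gamma\|\le\eta^{-2}$. Condition 2 fails with probability $o(1)$, since $g^{\mathsf T}\Gamma^{-1}g$ has the $\chi^2_n$ law.

For condition 3, let $\mu'_X$ be the part of $\mu_X$ coming from nonexceptional centres. By Step 1, $\mathbb E\mu'_X$ is within $O(\eta^{1/4})$ of $\mu^*$.

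The maximal correlation between two jointly Gaussian vectors equals their largest linear correlation [J, Chapter 10]. Take two nonexceptional stars, and for each an indicator depending on its first $d$ values of $g$. Their covariance is then at most $C\max|\Gamma_{uu'}|$, where $u$ and $u'$ range over the two stars. So the mass that $\mu'_X$ gives to any one point has variance at most
$$Cn^{-2}\sum_{u,u'}|\Gamma_{uu'}|\le Cn^{-1/2}\|\Gamma\|\le Cn^{-1/2}\eta^{-2}.$$
Only $O(\eta^{-3d})$ points are compatible with condition 1, and the others have superpolynomially small total expected mass. Therefore
$$\mathbb E\|\mu_X-\mu^*\|_{TV}\le C\eta^{1/4}+C\eta^{-3d-1}n^{-1/4}\le C'\eta^{1/4}.$$
Markov's inequality proves the claim.

**Step 3: there are many labellings.** To $X\in\mathcal B$ associate the labelling
$$x(v,u)=(\lfloor X_v/\eta\rfloor,\omega(v,u)).$$
These labellings use a common set of $O(\eta^{-3})$ symbols, which is fewer than $|\mathcal A|$. Let $\mathcal X$ be the set of labellings obtained. Then $|\mathcal X|\ge\eta^{-n}\operatorname{vol}(\mathcal B)$.

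On $\mathcal B$, the density of $X$ is at most $(2\pi)^{-n/2}(\det\Gamma)^{-1/2}e^{-(1-\eta)n/2}$. The function $x\mapsto\log|x-z|$ is $\eta^{-1}$-Lipschitz, so (G1) and (1) give
$$\frac1{2n}\log\det\Gamma=\log s-\frac1n\sum_i\log|\lambda_i-z|=\log s+\Phi(Y)+O(\eta).$$
Since $\mathbb P(X\in\mathcal B)\ge1/2$, it follows that
$$\frac1n\log|\mathcal X|\ge\frac12\log\frac{2\pi es^2}{\eta^2}+\Phi(Y)-O(\eta).\tag{3}$$

**Step 4: their entropies are small.** Fix $X\in\mathcal B$. The star label $(y_1,\dots,y_d)$ is determined by $U$ and the integer
$$J=k_1+\dots+k_d-\lfloor\lambda k_0\rfloor=\eta^{-1}\big((A-\lambda)X\big)(v_0)+O(1).$$
By condition 2,
$$\|(A-\lambda)X\|^2=\|(A-\lambda)g\|^2\le s^2g^{\mathsf T}\Gamma^{-1}g\le s^2(1+\eta)n.$$
Thus (a) and (2) give $H(J)\le\frac12\log(2\pi es^2/\eta^2)+O(\eta^{1/2})$.

The edge label $y_1$ is equivalent to $(k_0,k_1,\omega_1)$, which is a marginal of $U$. Apply condition 3, (b) and (c) to $U$ and to this marginal. The terms $-d\log\eta$ cancel, leaving
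$$\Sigma(x)\le\frac12\log\frac{2\pi es^2}{\eta^2}+\Phi(V)+H(\omega_*\mid V)-\frac d2H(\omega_1\mid V_0,V_1)+O(\eta^{1/4}\log n).\tag{4}$$

By (G4), $n^{-1}\log|\mathcal X|\le\max_{x\in\mathcal X}\Sigma(x)+O(n^{-1/2}\log n)$. Finally, $\sqrt{1-r^2}\,V_j=\langle Z_r,w_j\rangle$, and $Z_r$ has mean zero and identity covariance. Therefore
$$\Phi(Y)-\Phi(V)=D(Z_r)-\tfrac d2D(P_1Z_r).$$
Comparing (3) with (4) proves the proposition with $\delta=a/5$. ∎

## 4. Gaussian waves throughout the spectrum

**Lemma 7.** There are $c>0$ and a neighbourhood of $I$ such that the following holds for $\lambda$ in that neighbourhood and $k\in\{3,4\}$. Let $T$ be a symmetric $k$-tensor on $\mathbb R^d$ that is invariant under the permutations of the $u_i$. Suppose that $T_i=P_i^{\otimes k}T$ is invariant under $\tau_i$. Then
$$\|T\|^2-\tfrac d2\|T_1\|^2\ge c\|T\|^2.$$

*Proof.* The hypotheses are closed conditions on $(\lambda,T)$. By compactness, it suffices to show that the left side is positive when $\lambda\in I$ and $T\ne0$.

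In the basis $(w_0,u_i)$ of $E_i$, we have $\tau_i=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\ \sin\vartheta&-\cos\vartheta\end{pmatrix}$. Define
$$Q_i=\frac12\begin{pmatrix}1&0\\0&1\end{pmatrix}+\frac{d-2}{2d\sin\vartheta}\begin{pmatrix}-\sin\vartheta&\cos\vartheta\\ \cos\vartheta&\sin\vartheta\end{pmatrix},$$
extended by zero on $E_i^\perp$. It has three properties.

* Its diagonal entries are $1/d$ and $(d-1)/d$. Since $\sum_iu_i=0$ and $\sum_iu_iu_i^{\mathsf T}=\frac d{d-1}\mathrm{Id}$ on $w_0^\perp$, we get $\sum_iQ_i=\mathrm{Id}$.
* The last matrix anticommutes with $\tau_i$, so $Q_i+\tau_iQ_i\tau_i=P_i$.
* Its eigenvalues on $E_i$ are $\frac12\pm\frac{d-2}{2\sqrt{d^2-\lambda^2}}$. So it is positive definite on $E_i$ in the interior of $I$, and is a rank-one projection at the endpoints.

Consequently,
$$\|T\|^2=\sum_i\langle T,(Q_i\otimes\mathrm{Id}^{\otimes(k-1)})T\rangle\ge\sum_i\langle T_i,(Q_i\otimes P_i^{\otimes(k-1)})T_i\rangle=\frac12\sum_i\|T_i\|^2.$$
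The last equality uses the $\tau_i$-invariance of $T_i$. The right side equals $\frac d2\|T_1\|^2$.

Suppose equality holds, and put $p(y)=T(y,\dots,y)$. Then $\big(Q_i\otimes(\mathrm{Id}-P_i^{\otimes(k-1)})\big)T=0$ for every $i$. In other words,
$$\partial_vp(y)\text{ depends only on }P_iy\text{ whenever }v\in\operatorname{ran}Q_i.\tag{5}$$

Put $e_i=d^{-1/2}w_0\pm\sqrt{(d-1)/d}\,u_i$, using the sign of $\lambda$ (plus if $\lambda=0$). These vectors form an orthonormal basis, and $e_i\in\operatorname{ran}Q_i$, also at the endpoints. Write $y_i=\langle y,e_i\rangle$ and $S=\sum_iy_i=\sqrt d\,\langle y,w_0\rangle$.

By (5) and symmetry, $\partial_ip=R(y_i,S)$ for a single homogeneous polynomial $R$. Equality of mixed partial derivatives gives $(\partial_SR)(y_1,S)=(\partial_SR)(y_2,S)$. Since $d\ge3$, the forms $y_1,y_2,S$ are linearly independent. So $\partial_SR$ depends only on $S$, and
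$$p=B_1\sum_iy_i^k+B_2S^k$$
for some constants $B_1,B_2$.

*Interior of $I$.* Here (5) applies to $v=w_0$ and $i=1$. So $B_1\sum_jy_j^{k-1}$ is a function of $(y_1,S)$, which forces $B_1=0$. Invariance under $\tau_1$ then gives $B_2\langle y,w_0\rangle^k=B_2\langle y,w_1\rangle^k$ on $E_1$, so $B_2=0$.

*Endpoints of $I$.* Put $e'=(d-1)^{-1/2}\sum_{j\ge2}e_j$, so that $e_1,e'$ is an orthonormal basis of $E_1$. From $Q_1=e_1e_1^{\mathsf T}$ and $\tau_1Q_1\tau_1=P_1-Q_1$ we get $\tau_1e_1=\pm e'$. Hence
$$p(xe_1+x'e')=B_1\big(x^k+(d-1)^{1-k/2}x'^k\big)+B_2\big(x+\sqrt{d-1}\,x'\big)^k$$
is symmetric in $x,x'$ up to an overall sign. Comparing the coefficients of $x^{k-1}x'$ and $xx'^{k-1}$ gives $B_2=0$. Comparing those of $x^k$ and $x'^k$ then gives $B_1=0$.

In both cases $T=0$. ∎

*Proof of Theorem 3.* By (G1), $|W|\le M$ for some $M=(\log n)^{O(1)}\ge2$. Take $r=n^{-\delta/9}$. The density of $Z_r$ with respect to the standard Gaussian has the Hermite expansion $1+\sum_{k\ge3}r^kg_k$, where
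$$g_k=\sum_{|\beta|=k}\frac{\mathbb E\,\mathrm{He}_\beta(W)}{\beta!}\mathrm{He}_\beta.$$
The terms $k=1,2$ vanish because $W$ has mean zero and identity covariance.

Mehler's identity states that
$$\sum_\beta t^{|\beta|}\frac{\mathrm{He}_\beta(w)^2}{\beta!}=(1-t^2)^{-d/2}e^{t|w|^2/(1+t)}.$$
Taking $t=M^{-2}$ gives $\|g_k\|_2\le CM^k$. Hypercontractivity [J, Chapter 5] gives $\|g_k\|_3\le2^{k/2}\|g_k\|_2$. For $k=3,4$ we have $\|g_k\|_2^2=\|T^{(k)}\|^2/k!$, where $T^{(k)}$ is the $k$-th cumulant tensor of $W$.

Since $(1+x)\log(1+x)=x+x^2/2+O(|x|^3)$ for all $x\ge-1$, we obtain
$$D(Z_r)=\sum_{k=3,4}\frac{r^{2k}}{2\,k!}\|T^{(k)}\|^2+O((rM)^9).$$
The same formula holds for $P_1Z_r$, with $P_1^{\otimes k}T^{(k)}$ in place of $T^{(k)}$.

By §2.2, these cumulant tensors satisfy the hypotheses of Lemma 7. Proposition 6 with constant marks therefore gives
$$cr^8\|T^{(4)}\|^2\le n^{-\delta}+C(rM)^9.$$
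Thus $\|T^{(4)}\|^2\le CrM^9$. Since $T^{(4)}(w_0,w_0,w_0,w_0)=n^{-1}\sum_vf(v)^4-3$, the first assertion follows.

Now take any sequence of eigenpairs of good graphs, with $n\to\infty$ and eigenvalues tending to $\lambda$. The lifts are tight. By (G3), every subsequential limit has the form $\sigma\Psi^{\lambda'}$. The fourth moments are bounded, so covariances converge. The variance gives $\sigma=1$, and the covariance across an edge gives $\lambda'=\lambda$. Compactness gives the uniform statement. ∎

An *admissible sequence* is a sequence of good graphs, with sizes $n\to\infty$, together with eigenvectors $f_n$ whose eigenvalues converge to some $\lambda$. Necessarily $\lambda\in I$. We have just shown that the lifts of $f_n$ converge to $\Psi^\lambda$.

**Proposition 8.** Take arbitrary markings along an admissible sequence. Suppose that the values and marks on a random star converge jointly in law to $(\Psi_0,\dots,\Psi_d,\omega_*)$. Then
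$$H(\omega_*\mid\Psi_0,\dots,\Psi_d)\ge\tfrac d2H(\omega_1\mid\Psi_0,\Psi_1).$$

*Proof.* The vectors $W_n$ converge, jointly with the marks, to a standard Gaussian $W$. Fix $r<1$, and let $Z_{r,n}$ and $Z_r$ be their noisy versions.

The joint densities of $Z_{r,n}$ and the marks converge pointwise, hence in $L^1$. The mark alphabet is fixed, so both conditional entropies in Proposition 6 converge.

Second moments also converge, so we may couple the vectors with $\mathbb E|W_n-W|^2\to0$. Convexity of relative entropy gives
$$D(P_1Z_{r,n})\le\frac{r^2}{2(1-r^2)}\mathbb E|W_n-W|^2\longrightarrow0.$$
Since $D(Z_{r,n})\ge0$, Proposition 6 and data processing yield
$$H(\omega_*\mid Z_r)\ge\tfrac d2H(\omega_1\mid P_1Z_r)\ge\tfrac d2H(\omega_1\mid P_1W).$$
Mutual information is lower semicontinuous under weak convergence. Hence $\limsup_{r\to1}H(\omega_*\mid Z_r)\le H(\omega_*\mid W)$, which finishes the proof. ∎

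## 5. Infinite clusters of the Gaussian wave

Fix $\lambda\in I$ and $\alpha\in\mathbb R$. A vertex $v$ is *open* if $\Psi_v>\alpha$. A *cluster* is a component of open vertices. A *ray* is a one-sided infinite simple path of open vertices. A *branch vertex* is a vertex from which rays leave along at least three different edges.

We use the Markov property of $\Psi$ [E, §2]: given the values at the endpoints of an edge, the two sides of that edge are independent. More explicitly, orient the tree away from the edge. If a vertex has value $y$ and its parent has value $x$, its children have values
$$\frac{\lambda y-x}{d-1}+\zeta_j\qquad(1\le j\le d-1).$$
The vectors $(\zeta_j)$ at different vertices are independent, identically distributed, centred Gaussians, independent of the starting edge. This holds because a difference of two sibling values is, by symmetry, uncorrelated with every value outside their two subtrees. Each $\zeta_j$ has the same variance $\sigma_0^2$, which is positive because $w_0,w_1,w_2$ are linearly independent.

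For an edge $vu$, let $q_j(x,y)$ be the probability that at least $j$ rays begin with $v,u$, given $(\Psi_v,\Psi_u)=(x,y)$. The recursion defines this for all $(x,y)$. Write $q=q_1$.

**Lemma 9.** Suppose $\theta(\lambda,\alpha)>0$. Then:

1. $q>0$ everywhere on $(\alpha,\infty)^2$;
2. the root is a branch vertex with positive probability;
3. almost surely, every infinite cluster contains a bi-infinite path.

Moreover, $\theta(\lambda,\alpha)=0$ if $d=3$, $\lambda\le0$ and $\alpha\ge0$.

*Proof.* Let $\zeta,\zeta'$ be independent $N(0,\sigma_0^2)$ variables. For $x,y>\alpha$,
$$q_j(x,y)\ge\mathbb E\,q_j\Big(y,\frac{\lambda y-x}{d-1}+\zeta\Big).$$
Applying this twice shows that if $q_j$ is positive on a set of positive measure, it is positive on all of $(\alpha,\infty)^2$. This proves 1.

Next suppose $d=3$, $\lambda\le0$ and $\alpha\ge0$. For $x,y\ge0$, the value at each of the two children has mean at most $-x/2$. On $(0,\infty)$ its density is therefore at most that of $\zeta$. A union bound over the children gives
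$$q(x,y)\le\mathbb E\,q(y,|\zeta|),\qquad q(x,y)\le2\|q\|_\infty\mathbb P(\zeta>x/2).$$
Using the first bound twice and then the second, we get
$$\|q\|_\infty\le\mathbb E\,q(|\zeta|,|\zeta'|)\le2\mathbb P(\zeta'>|\zeta|/2)\,\|q\|_\infty.$$
The last coefficient is less than one. So $q=0$, which proves the final assertion.

In all other cases $\mathbb P(\Psi_0,\Psi_1,\Psi_2,\Psi_3>\alpha)>0$. For $d\ge4$, these four variables have a positive joint density. For $d=3$, their support is the hyperplane $x_1+x_2+x_3=\lambda x_0$. It contains $(x,\lambda x/3,\lambda x/3,\lambda x/3)$, and we take $x$ large if $\lambda>0$, or $x=0$ if $\alpha<0$. Now 1 and the Markov property give 2. It follows that $q_2>0$ on $(\alpha,\infty)^2$.

Suppose 3 fails. In an infinite cluster without a bi-infinite path, exactly one ray starts at each vertex. So $q_1-q_2>0$ on a set of positive measure. By the Markov property, with positive probability exactly one ray begins with $v,u$ while at least two begin with $u,v$.

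On this event the cluster has branch vertices, all on the side of $v$. Its infinitely many vertices on the side of $u$ all have the same finite set of nearest branch vertices in the cluster. Let each open vertex split unit mass equally among the nearest branch vertices of its cluster, if there are any. Then some vertex receives infinite mass with positive probability, while every vertex sends at most one. This contradicts the mass-transport principle, by which the expected masses sent and received are equal [H]. ∎

The next proposition is the key to uniqueness of the giant component.

**Proposition 10.** Along an admissible sequence, let $\chi_n$ be arbitrary $\{0,1\}$-colourings of the vertices. Suppose the lifts of $(f_n,\chi_n)$ converge in law to $(\Psi,\chi)$, and that $\chi$ is almost surely constant on each cluster. Then there is a deterministic colour that all infinite clusters have almost surely.

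*Proof.* We may assume $\theta(\lambda,\alpha)>0$. The law of $(\Psi,\chi)$ is invariant under all automorphisms of $T_d$. Let $m(v,u)$ be the indicator that some ray begins with $v,u$. Define marks on the tree by
$$\omega(v,u)=\big(m(v,u),\ m(v,u)m(u,v)\chi(v)\big).$$

**Step 1: Proposition 8 applies to these marks.** On the finite graphs, replace $m(v,u)$ by the indicator that some nonbacktracking walk of length $R$ begins with $v,u$ and stays in $\{f_n>\alpha\}$. Replace $\chi$ by $\chi_n$. This local rule commutes with lifting.

For fixed $R$, the marked stars converge to the corresponding marked star on the tree, because $\mathbb P(\Psi_o=\alpha)=0$. As $R\to\infty$, the tree marks converge almost surely to $\omega$. Choosing $R=R_n\to\infty$ slowly gives the hypothesis of Proposition 8.

**Step 2: the ray indicators contribute equally to both sides.** Write $m_i=m(o,i)$ and $m_i'=m(i,o)$. Given $\Psi_0,\dots,\Psi_d$, the $m_i$ are independent Bernoulli variables with parameters $q(\Psi_0,\Psi_i)$. They then determine the $m_i'$, since
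$$m_i'=\mathbf 1_{\{\Psi_i>\alpha\}}\max_{j\ne i}m_j.$$
Given only $\Psi_0,\Psi_1$, the variables $m_1,m_1'$ are independent, with parameters $q(\Psi_0,\Psi_1)$ and $q(\Psi_1,\Psi_0)$. Hence
$$H\big((m_i,m_i')_{i\le d}\mid\Psi_0,\dots,\Psi_d\big)=d\,\mathbb E\,h_2(q(\Psi_0,\Psi_1))=\tfrac d2H(m_1,m_1'\mid\Psi_0,\Psi_1).\tag{6}$$

**Step 3: the colours.** Let $b_i=m_im_i'$, the indicator that the edge from $o$ to $i$ lies on a bi-infinite open path. Let $N=\sum_ib_i$. Then $N$ is never equal to $1$, and $N\ge3$ exactly when $o$ is a branch vertex. Define
$$\mathcal E_i=\sigma(\Psi_0,\Psi_i,m_i,m_i'),\qquad p=\mathbb P(\chi(o)=1\mid\mathcal E_1,\dots,\mathcal E_d),\qquad p_i=\mathbb E[p\mid\mathcal E_i].$$

Since $\chi$ is constant on clusters, the colour part of $\omega_i$ is $b_i\chi(o)$ in both directions. Subtract (6) from the inequality of Proposition 8, using the chain rule and symmetry in $i$. This gives the first inequality in
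$$\mathbb E[\mathbf 1_{\{N>0\}}h_2(p)]\ \ge\ \frac12\sum_i\mathbb E[b_ih_2(p_i)]\ \ge\ \mathbb E\Big[\frac N2h_2(p)\Big]\ \ge\ \mathbb E[\mathbf 1_{\{N>0\}}h_2(p)].$$
The second is Jensen's inequality, and the third holds because $N\ne1$. So all three are equalities. Since $h_2$ is strictly concave, almost surely
$$p=p_i\ \text{ on }\{b_i=1\},\qquad h_2(p)=0\ \text{ on }\{N\ge3\}.\tag{7}$$

**Step 4: $p$ is constant on $\{N>0\}$.** On $\{b_i=1\}$ we have $p_i=\pi(\Psi_0,\Psi_i)$, where
$$\pi(x,y)=\mathbb P(\chi(o)=1\mid\Psi_0=x,\Psi_1=y,b_1=1).$$
By Lemma 9(1), this is defined for almost every $(x,y)\in(\alpha,\infty)^2$. Invariance under reversal of the edge gives $\pi(x,y)=\pi(y,x)$ almost everywhere.

The triple $(\Psi_0,\Psi_1,\Psi_2)$ has a positive density. Given that it equals $(x,y,y')\in(\alpha,\infty)^3$, the event $\{b_1=b_2=1\}=\{m_1=m_2=1\}$ has probability $q(x,y)q(x,y')>0$. So (7) gives $\pi(x,y)=\pi(x,y')$ for almost every such triple.

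Thus $\pi$ depends only on its first argument. Being symmetric, it is almost everywhere a constant $\pi_0$. By Lemma 9(2) and (7), $\pi_0\in\{0,1\}$. Hence $\chi(o)=\pi_0$ almost surely on $\{N>0\}$. By invariance, every bi-infinite open path has colour $\pi_0$. By Lemma 9(3), so does every infinite cluster. ∎

## 6. Proofs of the main results

**Proposition 11.** Along any admissible sequence with limiting eigenvalue $\lambda$, and for any $\alpha_n\to\alpha\in\mathbb R$,
$$L_1(f_n,\alpha_n)/n\to\theta(\lambda,\alpha),\qquad L_2(f_n,\alpha_n)/n\to0.$$

*Proof.* Write $\theta=\theta(\lambda,\alpha)$, and let $\mathcal C$ be the cluster of $o$ in $\{\Psi>\alpha\}$.

Whether a vertex lies in a component of size at least $k$ is determined by its ball of radius $k$. All but $o(n)$ of these balls are trees, the lifts converge to $\Psi$, and $\mathbb P(\Psi_o=\alpha)=0$. So the fraction of vertices in components of $\{f_n>\alpha_n\}$ of size at least $k$ tends to $\mathbb P(|\mathcal C|\ge k)$.

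We may therefore choose $k_n\to\infty$, with $k_n=o(n)$, so that the components of size at least $k_n$ contain $(\theta+o(1))n$ vertices in total. Call these components *large*. It follows that $L_1+L_2\le(\theta+o(1))n$. It remains to prove $\liminf L_1/n\ge\theta$.

Suppose instead that $L_1/n\to\ell<\theta$ along a subsequence, and put $\gamma=(\theta-\ell)/2$. Give colour 1 to large components, one at a time, until at least $\gamma n$ vertices have colour 1. Give all other vertices colour 0. At most $(\gamma+\ell+o(1))n$ vertices have colour 1. So each colour occupies at least $(\gamma-o(1))n$ vertices of large components.

Pass to a subsequence along which the coloured lifts converge to $(\Psi,\chi)$. Adjacent open vertices have the same colour almost surely, so $\chi$ is constant on clusters. For each $j\in\{0,1\}$ and each $k$,
$$\mathbb P(\chi(o)=j,\ |\mathcal C|\ge k)\ge\gamma.$$
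Letting $k\to\infty$, both colours occur on infinite clusters with positive probability. This contradicts Proposition 10. ∎

*Proof of Theorem 2.* Let $(\lambda^{(j)},\alpha^{(j)})\to(\lambda,\alpha)$ in $I\times\mathbb R$. By (G1), every point of $I$ is the limiting eigenvalue of an admissible sequence. By Proposition 11, we can therefore choose good graphs of increasing sizes $n_j$, and eigenvectors $f^{(j)}$ with eigenvalues within $1/j$ of $\lambda^{(j)}$, such that
$$\big|L_1(f^{(j)},\alpha^{(j)})/n_j-\theta(\lambda^{(j)},\alpha^{(j)})\big|\le1/j.$$
These choices form an admissible sequence with limiting eigenvalue $\lambda$. Applying Proposition 11 to it gives $\theta(\lambda^{(j)},\alpha^{(j)})\to\theta(\lambda,\alpha)$.

Since $\theta(\lambda,\cdot)$ vanishes above $\alpha_c(\lambda)$, it also vanishes at $\alpha_c(\lambda)$. ∎

For very low levels we use Häggström's degree bound [H]. A finite tree has average degree less than 2. By mass transport, the expected degree of $o$ in the open subgraph is therefore at most $2(\mathbb P(\Psi_0>\alpha)-\theta)+d\theta$. This gives
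$$\theta(\lambda,\alpha)\ge\frac{d\,\mathbb P(\Psi_0>\alpha,\Psi_1>\alpha)-2\,\mathbb P(\Psi_0>\alpha)}{d-2}.\tag{8}$$
In particular $\theta\to1$ as $\alpha\to-\infty$. Also $\theta\le\mathbb P(\Psi_0>\alpha)\to0$ as $\alpha\to\infty$. Both limits are uniform in $\lambda$.

*Proof of Theorem 1.* The graph is good with probability tending to one. If the theorem failed, there would be an admissible sequence and levels $\alpha_n\to\alpha\in[-\infty,\infty]$ along which the quantity in the theorem stays bounded away from zero.

For finite $\alpha$, this contradicts Proposition 11 and Theorem 2.

For infinite $\alpha$, use the monotonicity of $L_1$ in the level, Proposition 11 at a fixed level, and the limits of $\theta$ above. If $\alpha=+\infty$, then $L_1/n$ and $\theta$ both tend to 0. If $\alpha=-\infty$, both tend to 1, and $L_2\le n-L_1=o(n)$. Each case is a contradiction. ∎

*Proof of Corollary 4.* Apply Theorem 1 to $f$ and to $-f$ at level 0.

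If $d\ge8$, then $|\lambda|/d<1/\sqrt2$ on $I$, so $\vartheta<3\pi/4$. Hence
$$\mathbb P(\Psi_0>0,\Psi_1>0)=\frac{\pi-\vartheta}{2\pi}>\frac18.$$
By (8) and compactness, $\min_{\lambda\in I}\theta(\lambda,0)>0$.

If $d=3$ and $\lambda\le0$, then $\theta(\hat\lambda,0)=0$ by Lemma 9. ∎
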